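\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\avg}[1]{\operatorname*{avg}_{#1}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{The Painlev\'e problem for $p$-Laplace and $p$-parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the compact sets in $\R^n$ that are removable for Lipschitz continuous $p$-harmonic functions, for all $n\ge2$ and $1<p<\infty$ and with no assumption on the size of the set. These sets do not depend on $p$, and they are described by a condition on Jones' $\beta$-numbers. For $p\ge2$, the same condition decides whether a cylinder $E\times(0,T)$ is removable for Lipschitz solutions of the parabolic $p$-Laplace equation.
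\end{abstract}

\maketitle

\section{Introduction}

We study removable singularities of Lipschitz continuous solutions to
\[
\Delta_pu=\div\big(|\nabla u|^{p-2}\nabla u\big)=0
\qquad\text{and}\qquad \partial_tu-\Delta_pu=0\,.
\]
A compact set $E\subset\R^n$ is called \emph{$p$-removable} if, for every open $\Omega\supset E$, each locally Lipschitz function in $\Omega$ that is $p$-harmonic in $\Omega\setminus E$ is $p$-harmonic in $\Omega$. For $\alpha$-H\"older solutions with $\alpha<1$, removability is decided by a Hausdorff measure. At the endpoint $\alpha=1$ the geometry of $E$ matters as well.

To state the results, we associate with a Radon measure $\mu$ and an open ball $B=B(x,r)$ the quantities
\[
\theta_\mu(B)=\frac{\mu(B)}{r^{n-1}},\qquad
\beta_\mu(B)^2=\inf_L\frac1{r^{n+1}}\int_B\dist(y,L)^2\,d\mu(y),
\]
where $L$ runs through the affine hyperplanes. We say that $E$ satisfies \eqref{J} if it supports a measure $\mu\neq0$ with
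\begin{equation}\tag{J}\label{J}
\sup_B\theta_\mu(B)<\infty
\quad\text{and}\quad
\iint_0^\infty\beta_\mu(B(x,r))^2\,\theta_\mu(B(x,r))\,\frac{dr}r\,d\mu(x)<\infty\,.
\end{equation}

\begin{theorem}\label{thm1}
Let $n\ge2$ and $1<p<\infty$. A compact set $E\subset\R^n$ is $p$-removable if and only if it does not satisfy \eqref{J}. In particular, $E$ is removable for Lipschitz $p$-harmonic functions if and only if it is removable for Lipschitz harmonic functions.
\end{theorem}

Thus the qualitative linear theory carries over to every $p$. For example, $p$-removability is invariant under bi-Lipschitz maps \cite{DT}, a union of two $p$-removable sets is $p$-removable, and there are $p$-removable sets of non-$\sigma$-finite $\cH^{n-1}$-measure \cite{MT}. The second result treats parabolic equations in the degenerate range.

\begin{theorem}\label{thm2}
Let $p\ge2$, let $\Omega\subset\R^n$ be open, and let $E\subset\Omega$ be compact. If $E$ does not satisfy \eqref{J}, then every $u\in C(\Omega\times(0,T))$ with locally bounded spatial gradient that solves $\partial_tu=\Delta_pu$ in $(\Omega\setminus E)\times(0,T)$ is a solution in $\Omega\times(0,T)$. If $E$ satisfies \eqref{J}, this fails for some Lipschitz function $u$.
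\end{theorem}

Carleson \cite{Ca} characterized the removable sets for H\"older continuous harmonic functions, and Kilpel\"ainen and Zhong \cite{KZ} did so for $p$-harmonic functions with $\alpha<1$. For parabolic equations, a sufficient condition is due to Kuusi, Mingione and Nystr\"om \cite{KMN}. Borowski, Elenius, Sch\"atzler and Stolnicki \cite{BESS} extended it to general operators and proved its necessity for $\alpha<1$ in the case of the $p$-Laplacian. At $\alpha=1$ these works show that $\cH^{n-1}(E)=0$ is sufficient in Theorems~\ref{thm1} and~\ref{thm2}, and \cite{BESS} points out that the Lipschitz case is of a different nature.

For $p=2$, the description of the removable sets is the Painlev\'e problem for Lipschitz harmonic functions. Sets of finite $\cH^{n-1}$-measure were treated by David and Mattila \cite{DM} and by Nazarov, Tolsa and Volberg \cite{NToV}. The general case was settled by Tolsa \cite{To} in the plane, and by Volberg \cite{Vo} and D\k{a}browski and Tolsa \cite{DT} in higher dimensions; see the survey \cite{To26}, and \cite{MPT} for the heat equation. These proofs rest on superposition and duality. As far as we know, no characterization among arbitrary compact sets was available for any $p\ne2$. We do not treat parabolic singular sets that move in time.

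Let us describe the proof. Its main tool is the stress--energy tensor, whose divergence is a bounded multiple of the Riesz measure $\mu$ of a Lipschitz supersolution. This replaces the antisymmetry of the Riesz kernel.

In Section~\ref{s3} we consider solutions whose gradient stays near a nonzero vector, and compare their gradient in $L^2(\mu)$ with that of the Newtonian potential of $\mu$. The error is controlled by Weiss' monotonicity formula \cite{We}, averaged over the center.

In Section~\ref{s4} we construct singular solutions. We switch the measure off where the gradient becomes large, and a John--Nirenberg argument shows that a fixed part of the mass survives. This replaces the duality argument of \cite{DO}.

In Section~\ref{s5} we deal with arbitrary Lipschitz supersolutions, to which the problem is reduced by the obstacle method of \cite{KZ}. At points of differentiability we truncate the gradient, using the observation from \cite{BESS} that truncation increases the Riesz measure on the contact set. At the other points, the blow-ups are nonlinear analogues of the reflectionless measures of \cite{JN}. We study them at an extremal value of the gradient, in the spirit of \cite{DS}, and find a piece of a Lipschitz graph in $E$.

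\section{Assumptions and preliminary results}

\subsection{Notation}
We write $tB$ for the concentric dilate of a ball $B$, and $B_R=B(0,R)$. Lebesgue means are denoted by $g_B$ or $\avg{B}g$. To \emph{normalize} $B(x,r)$ means to replace each function $u$ by $u(x+r\,\cdot)/r$, which preserves gradients and densities. We let $\rho(B,B')$ be the hyperbolic distance of two balls, viewed as points $(x,r)\in\R^{n+1}_+$. A \emph{wedge} along a hyperplane $L$ is a continuous function that is affine on each side of $L$. We put $\sigma_L=\cH^{n-1}|_L$.

\subsection{The linear theory}
Condition \eqref{J} is invariant under invertible linear maps and is inherited by smaller nonzero measures. We use the following known results.

\begin{lemma}\label{lin}
Let $E\subset\R^n$ be compact.
\begin{enumerate}
\item[(a)] $E$ is $2$-removable if and only if \eqref{J} fails \cite{DT}.
\item[(b)] If \eqref{J} holds, then $E$ supports a measure $\mu\ne0$ with bounded $\theta_\mu$ whose truncated $(n-1)$-dimensional Riesz transforms are uniformly bounded in $L^2(\mu)$ \cite{Vo}, and hence in $L^3(\mu)$ \cite{NTrV}.
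\item[(c)] If $E$ meets a Lipschitz graph in positive $\cH^{n-1}$-measure, then $E$ is not $2$-removable; see \cite{NToV}.
\end{enumerate}
\end{lemma}

The bounds in (b) hold uniformly for the mollifications $\mu_\delta$ of $\mu$. Indeed, write $g\mu_\delta$ as an average of translates of the measures $g(\cdot+z)\mu$, and compare with the transform truncated at $4\delta$. The error kernel is at most $C\delta|x-y|^{1-n}(\delta+|x-y|)^{-1}$, so Schur's test applies.

\subsection{Structural assumptions}
We consider fields $A=DF$ of two kinds. The first is given by $F_p(\xi)=|\xi|^p/p$. The second kind is called \emph{almost linear}: $A(\xi)=\xi+N(\xi)$, where $N$ is smooth, $N(0)=0$, and
\[
|DN|+|D^2N|+|D^3N|\le\ve\quad\text{in }\R^n
\]
for a small $\ve=\ve(n)$. Given $\xi_0\ne0$, put $S=D^2F_p(\xi_0)^{1/2}$. The substitution
\begin{equation}\label{subst}
u(x)=\xi_0\cdot x+t\,w(S^{-1}x)
\end{equation}
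turns $\Delta_pu$ into a positive multiple of $\div DF(\nabla w)$, where $F\to|\xi|^2/2$ smoothly on bounded sets as $t\to0$. So for small $t$ the field $DF$ agrees on the unit ball with an almost linear one.

\subsection{Supersolutions and their force}
By a \emph{supersolution} we mean a Lipschitz function $u$ such that $\mu_u=-\div A(\nabla u)\ge0$. Cut-off functions show that $\theta_{\mu_u}(B)$ is bounded when $2B$ lies in the domain. If uniformly Lipschitz supersolutions converge locally uniformly, then their gradients converge in $L^q_{\rm loc}$ for all $q<\infty$ and their measures converge weakly; to see this, test with a cut-off times the difference from the limit.

Solutions are $C^{1,\alpha}$, also up to a flat boundary with affine data \cite{Di,Li}, and they are smooth where the gradient does not vanish. In particular, entire Lipschitz solutions are affine. For the obstacle problem we refer to \cite{HKM}.

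Define the stress tensor
\[
T(\xi,\eta)=\big(F(\xi)-F(\eta)-A(\eta)\cdot(\xi-\eta)\big)I-(\xi-\eta)\otimes\big(A(\xi)-A(\eta)\big),
\]
and let $(\div T)_i=\sum_j\partial_jT_{ij}$. For the Laplacian, $T(\xi,\eta)=T_0(\xi-\eta)$ with $T_0(\zeta)=\frac12|\zeta|^2I-\zeta\otimes\zeta$.

\begin{lemma}\label{force}
Let $u$ be a supersolution and $\mu=\mu_u$. There is a bounded Borel vector field $b$, called the \emph{force} of $u$, such that
\begin{equation}\label{divT}
\div T(\nabla u,\xi)=(b-\xi)\mu\quad\text{for all }\xi\in\R^n .
\end{equation}
At $\mu$-almost every point where $u$ is differentiable, $b=\nabla u$. More generally, suppose that $\bar u$ is smooth, $F$ is smooth near the range of $\nabla\bar u$, and $-\div A(\nabla\bar u)=k$ for a constant $k\ge0$ with $\mu_0=\mu-k\,dx\ge0$. Then
\begin{equation}\label{divT2}
\div T(\nabla u,\nabla\bar u)=(b-\nabla\bar u)\mu_0
+D^2\bar u\,\big(A(\nabla u)-A(\nabla\bar u)-DA(\nabla\bar u)\nabla(u-\bar u)\big).
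\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi\ge0$ be a test function, $|e|=1$, and $D_su=(u(\cdot+se)-u)/s$ for $s>0$. By convexity, $A(\nabla u)\cdot\nabla D_su\le D_sF(\nabla u)$. Testing with $\varphi D_su$ therefore gives
\[
\limsup_{s\to0}\int\varphi D_su\,d\mu\le\int\partial_eu\,A(\nabla u)\cdot\nabla\varphi-F(\nabla u)\partial_e\varphi\,dx
=\langle e\cdot\div T(\nabla u,0),\varphi\rangle .
\]
Using also $-e$, we get $\div T(\nabla u,0)=b\mu$ with $b$ bounded. Moreover, $b\cdot e$ dominates every weak-$*$ limit of $D_su$ in $L^\infty(\mu)$. This gives $b=\nabla u$ almost everywhere on the set of differentiability.

With $g=u-\bar u$ and $\bar A=A(\nabla\bar u)$ we have
\[
T(\nabla u,\nabla\bar u)-T(\nabla u,0)=(F(0)-F(\nabla\bar u))I+\nabla\bar u\otimes A(\nabla u)+\nabla g\otimes\bar A-(\bar A\cdot\nabla g)I .
\]
The product rule now yields \eqref{divT2}, and \eqref{divT} is the case of affine $\bar u$.
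\end{proof}

For $F_p$, let $B$ be normalized, $u=\bar u$ on $\partial B$, and $|\nabla\bar u|\ge c$, $|D^2\bar u|\le C$ in $\frac34B$. Then \eqref{divT2} and monotonicity give, for $\psi\in C_c^\infty(\frac34B)$,
\begin{equation}\label{far}
\Big|\int\psi(b-\nabla\bar u)\,d\mu_0\Big|\lesssim\|\psi\|_{C^1}\int_{\frac34B}|\nabla(u-\bar u)|^2dx
\lesssim\|\psi\|_{C^1}\int_B(u-\bar u)\,d\mu_0 .
\end{equation}

Consider a non-affine wedge with slopes $a^\pm$ and unit normal $m$. Its force $b$ is determined by $T(a^+,b)m=T(a^-,b)m$. The tangential part of this identity gives $a^\pm=b+s_\pm m$. The normal part gives
\begin{equation}\label{wedge}
G(s_+)=G(s_-),\qquad G(s)=s\phi'(s)-\phi(s),\quad\phi(s)=F(b+sm).
\end{equation}
Since $G$ is strictly decreasing for $s<0$ and strictly increasing for $s>0$, the force lies strictly between $a^+$ and $a^-$. In the almost linear case, $s_+=-(1+O(\ve))s_-$.

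The next lemma is an elliptic version of the truncation estimate in \cite[Lemma 3.2]{BESS}.

\begin{lemma}\label{kato}
If $w\le u$ are supersolutions, then $\mu_w\ge\mu_u$ on $\{w=u\}$.
\end{lemma}

\begin{proof}
Test the difference of the equations with $\varphi\,(1-(u-w)/s)_+$, where $\varphi\ge0$. The term in which the second factor is differentiated is nonnegative by monotonicity. The other term tends to zero as $s\to0$, because $\nabla u=\nabla w$ a.e.\ on $\{u=w\}$.
\end{proof}

\subsection{Weighted estimates}
Put $\omega(y)=(1+|y|^2)^{-n/2-1/4}$ and
\[
\|g\|=\|g\|_{L^2(\omega)},\qquad\osc g=\inf_c\|g-c\| .
\]
For a hyperplane $L$, let $\cT$ consist of the vector fields that are $C^{2,1/2}$ up to $L$ from both sides, with derivatives of order $k\le2$, and local H\"older seminorm ($k=5/2$), bounded by $(1+|y|)^{-k}\omega(y)$. Set
\[
\|g\|_*=\sup_{\varphi\in\cT}\int\varphi\cdot g\,dy\lesssim\|g\| .
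\]
Let $\Pi=\nabla\Delta^{-1}\div$. On bounded fields it is defined modulo constants.

\begin{lemma}\label{Pi}
We have $\osc\Pi g\lesssim\osc g$. If $\varphi\in\cT$ and $\int\varphi=0$, then $\Pi\varphi\in C\cT$.
\end{lemma}

\begin{proof}
Split the field along dyadic annuli. For neighbouring annuli, use the $L^2$-boundedness of $\Pi$ in the first claim and Schauder estimates in the second. The latter apply because the even and odd parts of $\Delta^{-1}\div\varphi$ with respect to $L$ solve a Neumann and a Dirichlet problem in a half-space. For distant annuli, use the bounds $|\nabla^kK|\lesssim|y|^{-n-k}$ for the kernel $K$ of $\Pi$. Subtracting a constant in the first claim, and using $\int\varphi=0$ in the second, gains the ratio of the two radii. This beats the excess exponent $1/2$ in $\omega$.
\end{proof}

\section{Comparison with the Newtonian potential}\label{s3}

In this section $A$ is almost linear, $w\in C^{2,1/2}_{\rm loc}(\R^n)$, $|\nabla w|\le1$, and $\nu=-\div A(\nabla w)\ge0$ is not zero. Define $U$ and $h$ by
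\[
\nabla U=\nabla w+\Pi N(\nabla w),\qquad h=\nabla w-\nabla U .
\]
Then $-\Delta U=\nu$ and $\nabla U\in{\rm BMO}$, so $U$ is the Newtonian potential of $\nu$, renormalized by an affine function. We write $\theta=\theta_\nu$, and $P(B)$ for $\osc\nabla U$ computed after normalizing $B$. By Lemma~\ref{Pi}, in that normalization
\begin{equation}\label{osc}
\osc h\lesssim\ve P(B),\qquad\theta(B)\lesssim P(B)\approx\osc\nabla w\lesssim1 .
\end{equation}
We measure the failure of $U$ to be $1$-homogeneous about $x$ by
\[
Z_x(y)=U(x)-U(y)-\nabla U(y)\cdot(x-y),\qquad d(x,r)^2=r^{-n-2}\int_{B(x,r)}Z_x^2\,dy .
\]

Suppose that $B_0$ is a ball of radius $r_0$ and that
\begin{equation}\label{H}
\theta(B)\le\tau e^{\rho(B,B_0)/100}\quad\text{for all balls }B .
\end{equation}
Put $\Theta(B)=\sum_{j\ge0}2^{-j/4}\theta(2^jB)$. Then
\begin{equation}\label{dens}
P(B_0)^2\lesssim\tau\,\Theta(B_0)\lesssim\tau^2,\qquad d(x,Rr_0)\lesssim\tau R^{1/50}\quad(R\ge1,\ x\in RB_0).
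\end{equation}
To see this, split $U$ on a ball $B$ of radius $r$ into the Green potential of $\nu|_{2B}$ in $4B$ and a harmonic function. The first is at most $Cr\sum_j2^{-j}\sup_{y\in 4B}\theta(B(y,2^{3-j}r))$, and its Dirichlet energy is at most $\nu(2B)$ times this bound. The Hessian of the second is at most $Cr^{-1}\sum_j2^{-j}\theta(2^jB)$. Applying this to the balls $2^jB_0$ and $B(x,Rr_0)$ gives \eqref{dens}.

\begin{proposition}\label{main}
Assume \eqref{H}. Let $\chi$ be a standard cut-off function with $\chi=1$ on $1000B_0$ and $\supp\chi\subset2000B_0$. Let $U_\chi$ be the Newtonian potential of $\chi\nu$, and put
\[
\cE=\int\chi|\nabla U_\chi|^2d\nu+\tau^2\nu(2000B_0).
\]
Then
\begin{gather}
\int_{B_0}|\nabla U-(\nabla U)_{B_0}|^2d\nu+\int_{8B_0}\int_0^{256r_0}d(x,r)^2\,\frac{dr}r\,d\nu(x)\lesssim\cE,\label{mainA}\\
\int_{B_0}|h-h_{B_0}|^2d\nu\lesssim\ve^2\cE .\label{mainB}
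\end{gather}
\end{proposition}

The first estimate comes from an exact identity.

\begin{lemma}\label{weiss}
Let $U$ be the Newtonian potential of a compactly supported H\"older continuous density $\nu$. Then
\[
n\iint\frac{Z_x(y)^2}{|x-y|^{n+2}}\,dy\,d\nu(x)=|\mathbb S^{n-1}|\int|\nabla U|^2d\nu .
\]
\end{lemma}

\begin{proof}
Fix $x$ and write $y=x+e^t\vartheta$ and $U(y)-U(x)-\nabla U(x)\cdot(y-x)=e^t\phi(t,\vartheta)$. Then
\[
Z_x=e^t\phi_t,\qquad\Delta U=e^{-t}\big(\phi_{tt}+n\phi_t+(n-1)\phi+\Delta_{\mathbb S}\phi\big).
\]
Multiply these and integrate against $|y-x|^{-n}dy=dt\,d\vartheta$. The boundary terms
\[
\tfrac12\int_{\mathbb S^{n-1}}\phi_t^2+(n-1)\phi^2-|\nabla_\vartheta\phi|^2\,d\vartheta
\]
vanish in the limit at both ends, since $\phi$ tends to $0$ as $t\to-\infty$ and to a linear function as $t\to\infty$. Hence
\[
n\int Z_x^2|x-y|^{-n-2}dy=-\int Z_x(y)|x-y|^{-n}d\nu(y).
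\]
Now integrate against $d\nu(x)$ and symmetrize, using $Z_x(y)+Z_y(x)=(\nabla U(y)-\nabla U(x))\cdot(y-x)$ and $\int(y-x)|y-x|^{-n}d\nu(x)=-|\mathbb S^{n-1}|\nabla U(y)$.
\end{proof}

For \eqref{mainB} we approximate $U$ by wedges. If $B$ has radius $r$ and $\nu(B)>0$, let
\[
\Lambda(B)^2=\sum_{0\le i\le j}\frac{2^{-j/4}}{\nu(2^iB)}\int_{2^iB}d(x,2^{j+5}r)^2\,d\nu(x),
\]
and fix $x_B\in B$ with $\sum_j2^{-j/4}d(x_B,2^{j+5}r)^2\le\Lambda(B)^2$. If $\nu(B)=0$, put $\Lambda(B)=P(B)$.

\begin{lemma}\label{est}
Let $B=B_1$ and $\nu(B)>0$. Let $V$ be a wedge along $L\ni x_B$ with $V(x_B)=U(x_B)$ and $-\Delta V=\vartheta\sigma_L$. Put $f=U-V$ and $a=\Lambda(B)+\int_{B(x_B,1)}|f|\,dy$. Then
\[
\|\nabla f\|_*\lesssim a,\qquad\|\nabla f\|^2\lesssim(|\vartheta|+a)a .
\]
\end{lemma}

\begin{proof}
For dyadic $R\ge1$ let
\[
E_R=R^{-n-1}\int_{B_{4R}}|f|\,dy,\qquad a_R=E_R+\frac1{\nu(B_R)}\int_{B_R}d(x,32R)\,d\nu .
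\]
Along rays from $x_B$, the radial derivative of $f/|y-x_B|$ equals $Z_{x_B}/|y-x_B|^2$. Hence $E_R\lesssim a+\sum_{2^j\le R}d(x_B,2^{j+5})$, and so $\sum_RR^{-1/2}a_R^2\lesssim a^2$.

Let $\ell^\pm$ be the affine pieces of $V$, and let $x\in B_R$. Average $Z_x$ against a bump function in $B_{4R}$ on either side of $L$, and integrate by parts. This gives $|U(x)-\ell^\pm(x)|\lesssim R(d(x,32R)+E_R)$. Therefore
\[
|f(x)|+|\vartheta|\dist(x,L)\lesssim R\big(d(x,32R)+E_R\big).
\]
The equation $-\Delta f=\nu-\vartheta\sigma_L$ gives $\theta(B_R)\lesssim|\vartheta|+E_R$. Distinguishing the cases $E_R\le|\vartheta|$ and $E_R>|\vartheta|$ for the second bound, we obtain
\[
\int_{B_R}|f|\,d\nu\lesssim R^n(|\vartheta|+a_R)a_R,\qquad\int_{B_R}\dist(x,L)\,d\nu\lesssim R^na_R .
\]
Let $\psi\in C_c^2(B_R)$ satisfy $R^k|\nabla^k\psi|\le1$ for $k\le2$. Testing the equation for $f$ with $\psi\dist(\cdot,L)$ yields
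\begin{equation}\label{trace}
\Big|\int\psi f\,d\sigma_L\Big|\lesssim R^na_R .
\end{equation}
For $\varphi\in\cT$, integration by parts on both sides of $L$ and \eqref{trace} give $|\int\varphi\cdot\nabla f|\lesssim\sum_RR^{-1/2}a_R\lesssim a$.

Finally,
\[
\|\nabla f\|^2=\int f\omega\,d(\nu-\vartheta\sigma_L)+\tfrac12\int f^2\Delta\omega\,dy .
\]
The first term is at most $C(|\vartheta|+a)a$ by the above. By Sobolev interpolation on each $B_R$, the second is at most $\frac12\|\nabla f\|^2+C\sum_RR^{-1/2}E_R^2$.
\end{proof}

\begin{lemma}\label{dich}
There is $c_0=c_0(n)>0$ with the following properties. Call $B$ \emph{heavy} if $\theta(3B)\ge c_0P(B)$, and \emph{light} otherwise.
\begin{enumerate}
\item[(a)] If $B$ is light, then $P(B)\lesssim\Lambda(B)$.
\item[(b)] Let $B$ be heavy and normalized, $P=P(B)$ and $a=\min(P,\Lambda(4B))$. There is a wedge $V$ with $-\Delta V=\vartheta\sigma_L$ such that $f=U-V$ satisfies
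\begin{equation}\label{model}
|\vartheta|\lesssim P,\qquad\|\nabla f\|_*\lesssim a,\qquad\|\nabla f\|^2\lesssim Pa .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Normalize $B$; we may assume $\nu(B)>0$. In $B(x_B,2)$ write $U=g+\bar U$, where $g$ is the Newtonian potential of $\nu|_{B(x_B,2)}$. Then $\|g\|_{W^{1,1}(B(x_B,2))}\lesssim\theta(3B)$. So the harmonic function
\[
\bar U(y)+\nabla\bar U(y)\cdot(x_B-y)-U(x_B)
\]
has $L^1$-norm at most $C(\theta(3B)+\Lambda(B))$ there. Its Taylor term of degree $k$ at $x_B$ is $1-k$ times that of $\bar U-U(x_B)$. Hence Lemma~\ref{est} applies to $V=U(x_B)+\nabla\bar U(x_B)\cdot(y-x_B)$ with $a\lesssim\theta(3B)+\Lambda(B)$. This gives $P(B)\lesssim\theta(3B)+\Lambda(B)$, and (a) follows for small $c_0$.

(b) If $a=P$, take $V$ affine. Otherwise normalize $4B$ instead of $B$, which changes all norms by bounded factors, and write $\Lambda=\Lambda(4B)$.

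We have $\int\psi\,d\nu\lesssim P\|\nabla\psi\|_{L^2}$ for $\psi$ supported in $B_2$, and $\nu(B_1)\gtrsim P$. Since $(n-2)$-planes have zero capacity, $\nu|_{B_1}$ cannot concentrate near such a plane. Thus the covariance matrix of $\nu|_{B_1}/\nu(B_1)$ has $n-1$ eigenvalues bounded from below. Choose coordinates $(y',y_n)$ centered at $x_{4B}$, with $e_n$ the remaining eigenvector.

The function $x\mapsto Z_x(y)-Z_x(\tilde y)$ is affine with gradient $\nabla U(\tilde y)-\nabla U(y)$. Taking its variance and averaging over $y,\tilde y$, we find $c'\in\R^{n-1}$ with $\|\nabla'U-c'\|_{L^2(B_4)}\lesssim\Lambda$. Let $g(t)$ be the mean of $U(y',t)-U(0)-c'\cdot y'$ over $|y'|<1$. In the cylinder $\{|y'|<1,\ |y_n|<1\}$, Poincar\'e's inequality and the bound for $Z_0$ give
\[
\|U-U(0)-c'\cdot y'-g(y_n)\|_{L^1}+\|tg'-g\|_{L^1(-1,1)}\lesssim\Lambda .
\]
Since $(g/t)'=(tg'-g)/t^2$, the function $g$ differs from $g(\pm1)|t|$ by $O(\Lambda)$ in $L^1$ on $\{0<\pm t<1\}$. Apply Lemma~\ref{est} to $V=U(0)+c'\cdot y'+g(\pm1)|y_n|$. Finally, $|\vartheta|\lesssim P+\|\nabla f\|$ implies $|\vartheta|\lesssim P$.
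\end{proof}

For light $B$ put $B^*=B$ and $\gamma_B=h_B$. For heavy $B$ put $B^*=4B$, and let $\gamma_B$ be the mean of $h$ with respect to $\chi_B\nu$, where $\chi_B$ is a standard cut-off between $3B$ and $4B$.

\begin{lemma}\label{local}
Let $B$ have radius $r$, and let $\psi\in C_c^\infty(\frac12B)$ satisfy $r^k|\nabla^k\psi|\le1$ for $k\le4$. Then
\begin{equation}\label{avg}
\Big|\int\psi(h-\gamma_B)\,d\nu\Big|\lesssim\ve\Lambda(B^*)\nu(B^*),\qquad|\gamma_B-h_B|\lesssim\ve P(B).
\end{equation}
If $\tilde B$ meets $B$ and has radius between $r/2$ and $2r$, then $|\gamma_B-\gamma_{\tilde B}|\lesssim\ve\max(\Lambda(B^*),\Lambda(\tilde B^*))$.
\end{lemma}

\begin{proof}
Normalize $B$ and write $P=P(B)$.

\emph{Light balls.} Let $\bar U$ and $\bar w$ solve $\Delta\bar U=0$ and $\div A(\nabla\bar w)=0$ in $B$, with boundary values $U$ and $w$. Put $f=U-\bar U$ and $g=w-\bar w$. These functions vanish on $\partial B$, and $\div(M\nabla g)=\Delta f$ with $|M-I|\le\ve$. Hence
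\[
\|\nabla(g-f)\|_{L^2(B)}\lesssim\ve\|\nabla f\|_{L^2(B)}\lesssim\ve P .
\]
Interior estimates give $|D^2\bar w|\lesssim P$ in $\frac34B$. Since $\Delta(\bar w-\bar U)=-\div N(\nabla\bar w)$, \eqref{osc} and Schauder estimates give $|\nabla(\bar w-\bar U)-h_B|\lesssim\ve P$ in $\frac12B$.

Subtract the identities \eqref{divT2} for $w$ and for $U$, and use $T(\nabla w,\nabla\bar w)=T_0(\nabla g)+O(\ve|\nabla g|^2)$. This yields
\[
\Big|\int\psi(h-h_B)\,d\nu\Big|\lesssim\ve P\nu(B)+\ve\int_B|\nabla f|^2dy=\ve P\nu(B)+\ve\int_Bf\,d\nu .
\]
Let $\ell$ be the best affine approximation of $U$ in $L^2(2B)$. Since $U-\ell$ is superharmonic, $U-\ell\ge-CP$ on $\overline B$, and so $\bar U-\ell\ge-CP$. Averaging $Z_x$ gives $U(x)-\ell(x)\lesssim d(x,32)+P$. Thus $\int_Bf\,d\nu\lesssim(P+\Lambda(B))\nu(B)$, and \eqref{avg} follows from Lemma~\ref{dich}(a).

\emph{Heavy balls.} Let $V$ be a wedge satisfying \eqref{model} for some $a\le P$. We claim that there is a vector $\gamma$ with
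\begin{equation}\label{heavy}
\Big|\int\psi(h-\gamma)\,d\nu\Big|\lesssim\ve Pa\|\psi\|_{C^4}\quad\text{for all }\psi\in C_c^\infty(20B).
\end{equation}
Fix a bump function $\varrho$ in $B$ with integral one. Adding a linear function to $V$, we may assume $\int\varrho\nabla f=0$. Let $W$ be a wedge along $L$ with $-\div A(\nabla W)=\vartheta\sigma_L$ and $\int\varrho\nabla W=\int\varrho\nabla w$. It exists by the contraction principle, and its jump is $1+O(\ve)$ times that of $V$. Put $g=w-W$. Then
\[
\nabla(g-f)=-\Pi\big(N(\nabla w)-N(\nabla W)\big)+\text{const},\qquad\int\varrho\nabla(g-f)=0 .
\]
Lemma~\ref{Pi} gives $\|\nabla(g-f)\|\lesssim\ve\|\nabla f\|$.

Next, let $\varphi\in\cT$ and $\varphi_0=\varphi-\varrho\int\varphi$. Then
\[
\int\varphi\cdot\nabla(g-f)\,dy=-\int\Pi\varphi_0\cdot\big(DN(\nabla W)\nabla g+O(\ve|\nabla g|^2)\big)\,dy .
\]
The matrix $DN(\nabla W)$ is constant on each side of $L$. So by Lemma~\ref{Pi}, $\|\nabla(g-f)\|_*\lesssim\ve\|\nabla g\|_*+\ve\|\nabla g\|^2$. Therefore $\|\nabla(g-f)\|_*\lesssim\ve a$.

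Let $b_W$ and $b_V$ be the forces of the two wedges, or their gradients if $\vartheta=0$. By \eqref{wedge}, $\nabla W-b_W=\nabla V-b_V+O(\ve|\vartheta|)$. Put $\gamma=b_W-b_V$. By \eqref{divT}, $(h-\gamma)\nu$ is the divergence of
\[
\big[T(\nabla w,b_W)-T(\nabla W,b_W)\big]-\big[T_0(\nabla U-b_V)-T_0(\nabla V-b_V)\big].
\]
Expanding around $\nabla W$ and $\nabla V$, we write this tensor as
\[
M_1\nabla(g-f)+M_2\nabla g+T_0(\nabla g)-T_0(\nabla f)+O(\ve|\nabla g|^2).
\]
Here $M_1$ and $M_2$ are constant on each side of $L$, with $|M_1|\lesssim|\vartheta|$ and $|M_2|\lesssim\ve|\vartheta|$. Testing with $\nabla\psi$ proves \eqref{heavy}.

Taking $\psi=\chi_B$ and using $\int\chi_B\,d\nu\gtrsim P$, we see that $\gamma$ may be replaced by $\gamma_B$. Lemma~\ref{dich}(b) now gives the first estimate in \eqref{avg}. An affine $V$ with $a=P$ has $\gamma=\int\varrho h$, which gives the second.

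\emph{Neighbours.} We always have $|\gamma_B-\gamma_{\tilde B}|\lesssim\ve P$. This suffices if one of the balls is light. If both are heavy, apply \eqref{heavy} with $\psi=\chi_{\tilde B}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
Normalize $B_0$. By \eqref{dens}, the harmonic function $U-U_\chi$ has Hessian $O(\tau)$ in $300B_0$. Also, $|\nabla U_\chi|$ has mean $O(\tau)$ over $B_0$. So \eqref{mainA} follows from Lemma~\ref{weiss}, applied to $\chi\nu$.

For $k\ge0$, take a lattice family of balls $B$ of radius $2^{-k}$ with bounded overlap, and a smooth partition of unity $\varphi_B$ with $\supp\varphi_B\subset\frac14B$. Let $\gamma_k=\sum_B\varphi_B\gamma_B$. Then $\gamma_k\to h$ locally uniformly, and $|\gamma_0-h_{B_0}|\lesssim\ve\tau$ on $2B_0$. Pointwise,
\[
|h-\gamma_k|^2-|h-\gamma_{k+1}|^2\le2(h-\gamma_k)\cdot(\gamma_{k+1}-\gamma_k).
\]
Sum over $k$ and integrate against $\chi_0\nu$, where $\chi_0$ is a cut-off between $B_0$ and $2B_0$. The right-hand side becomes a sum of terms
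\[
2\int\chi_0\varphi_B\varphi_{B'}\varphi_{B''}(h-\gamma_B)\cdot(\gamma_{B''}-\gamma_{B'})\,d\nu ,
\]
where $B,B'$ are of generation $k$ and $B''$ is of generation $k+1$. Let $\hat B$ be the one of the three balls with the largest $\Lambda(\hat B^*)$. Replacing $\gamma_B$ by $\gamma_{\hat B}$ and using Lemma~\ref{local}, we bound the term by $C\ve^2\Lambda(\hat B^*)^2\nu(\hat B^*)$. It remains to show that
\[
\sum_B\Lambda(B^*)^2\nu(B^*)\lesssim\cE,
\]
where $B$ runs through the balls of all generations that meet $2B_0$.

For balls $Q$ of a common radius $r$ and of bounded overlap, and for any $x$ and $i$,
\[
\sum_{Q:\,x\in2^iQ}\frac{\nu(Q)}{\nu(2^iQ)}\lesssim1 .
\]
This is clear for $i\le1$. For $i\ge2$, sort the centers into boundedly many sets of diameter $2^{i-1}r$; then $2^iQ$ contains all balls in the group of $Q$. Hence, by \eqref{mainA}, the terms in the definition of $\Lambda(B^*)$ with $2^jr\le4$ contribute at most $C\cE$, where $r$ is the radius of $B^*$. By \eqref{dens}, the remaining terms contribute at most
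\[
C\sum_k\sum_{j\ge k}(j+1)2^{-j/4}2^{(j-k)/25}\tau^2\nu(8B_0)\lesssim\cE .\qedhere
\]
\end{proof}

\section{Construction of singular solutions}\label{s4}

\begin{proposition}\label{constr}
If $E$ satisfies \eqref{J}, there is a Lipschitz function on $\R^n$ that is $p$-harmonic in $\R^n\setminus E$ but not in $\R^n$.
\end{proposition}

\begin{proof}
By \eqref{subst} and the linear invariance of \eqref{J}, it suffices to treat an almost linear $A$ and to find a solution with $|\nabla w|\le1$. Take $\mu$ from Lemma~\ref{lin}(b). Multiply it by a constant so that, for all $\delta$, the densities of $\mu_\delta$ and the norm of the Riesz transform in $L^3(\mu_\delta)$ are at most $\lambda$. Here $\lambda=\lambda(n)$ will be small.

\emph{Step 1: A regularized problem.} Let $m(\xi)=(1-|\xi|)_+$. We solve
\[
-\div A(\nabla w)=\nu,\qquad\nu=m(\nabla w)\mu_\delta .
\]
For a bounded, compactly supported right-hand side with Newtonian potential $U$, the equation $\nabla w=\nabla U-\Pi N(\nabla w)$ is solved by contraction in $L^{2n}(\R^n)$. Difference quotients give $\nabla w\in W^{1,2n}(\R^n)$. So Schauder's fixed point theorem in $C(\supp\mu_\delta)$ provides a solution. It belongs to $C^{2,1/2}_{\rm loc}$, and $\nabla w\to0$ at infinity. In the bounded open set $\{|\nabla w|>1\}$ the equation is homogeneous, so $|\nabla w|^2$ obeys the maximum principle there. Hence this set is empty.

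We shall prove that $\nu(\R^n)\ge c\mu(\R^n)$ with $c$ independent of $\delta$. Letting $\delta\to0$ then gives a $1$-Lipschitz supersolution whose measure is nonzero and supported in $E$.

\emph{Step 2: Densities.} Write $\xi_B=(\nabla w)_B$ and $m_B=1-|\xi_B|$. Normalize $B$, and let $\psi$ be a cut-off between $B$ and $2B$. We have $m(\nabla w)\le m_B-e\cdot(\nabla w-\xi_B)$ for a suitable unit vector $e$. By \eqref{divT}, $|\int\psi(\nabla w-\xi_B)\,d\nu|\lesssim P(B)^2$. Therefore
\[
\Big(\int\psi\,d\nu\Big)^2\le\int\psi\,d\mu_\delta\int\psi\,m(\nabla w)\,d\nu\lesssim\lambda\Big(m_B\int\psi\,d\nu+P(B)^2\Big),
\]
and so $\theta(B)\lesssim\lambda m_B+\sqrt\lambda P(B)$.

Let $\tilde m_B=\sup_{B'}e^{-\rho(B,B')/100}m_{B'}$ and $K=\sup_B\theta(B)/\tilde m_B$. The number $K$ is finite, because $\nu$ has a bounded, compactly supported density and $m_B\to1$ for large balls. By \eqref{dens}, $P(B)\lesssim K\tilde m_B$. Thus $K\lesssim\lambda+\sqrt\lambda K$, that is, $K\lesssim\lambda$. In particular,
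\[
|m_B-m_{B'}|\lesssim\lambda\tilde m_B\quad\text{if }\rho(B,B')\le1 .
\]
Given $B$, choose $B'$ with $e^{-\rho(B,B')/100}m_{B'}\ge\frac12\tilde m_B$. Summing the last estimate along the geodesic from $B$ to $B'$ gives $|m_B-m_{B'}|\lesssim\lambda m_{B'}$. Hence $\tilde m_B\le4m_B$.

Thus \eqref{H} holds for every $B_0$ with $\tau=C\lambda m_{B_0}$. Moreover, $m_{B(x,r)}\ge c(x)r^{1/100}$ for $r<1$. As $\nabla w$ is locally Lipschitz, this forces $m(\nabla w)>0$ everywhere.

\emph{Step 3: Variance.} Let $V(B)=\int_B|\nabla w-\xi_B|^2d\nu$. H\"older's inequality and the $L^3$-bound give
\[
\int\chi|\nabla U_\chi|^2d\nu\lesssim\lambda^2\int\chi^3m(\nabla w)^3d\mu_\delta\le\lambda^2\int_{2000B}m(\nabla w)^2d\nu .
\]
So Proposition~\ref{main} yields
\[
V(B)\lesssim\lambda^2m_B^2\,\nu(2000B)+\lambda^2V(2000B).
\]
Call $B$ \emph{dense} if $\theta(B)\ge\Theta(B)/20$. For such a ball, $\nu(2^jB)\lesssim2^{jn}\nu(B)$. Since $V$ is bounded and $\lambda$ is small, iteration gives
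\begin{equation}\label{var}
V(B)\lesssim\lambda^2m_B^2\,\nu(B)\quad\text{for dense }B .
\end{equation}

\emph{Step 4: The mass survives.} Let $0<t\le\frac12$ and $m(\nabla w(x))<t/4$. Consider the balls $B=B(x,2^{-k})$. By \eqref{dens},
\[
|m_B-m_{2B}|\lesssim(\lambda m_B\Theta(B))^{1/2}\lesssim\lambda m_B .
\]
So there is a run of consecutive such balls with $m_B\in[t/2,t]$, along which $m_B$ falls from above $0.9t$ to below $0.6t$. If $B$ is not dense, then $\Theta(B)\le0.9\,\Theta(2B)$. If no ball of the run were dense, the total change of $m_B$ along it would thus be $O(\lambda t)$, which is impossible.

Hence $x$ is the center of a dense ball $B$ with $m_B\in[t/2,t]$. By \eqref{var} and Chebyshev's inequality,
\[
\nu\big(B\cap\{m(\nabla w)<t/4\}\big)\lesssim\lambda^2\nu(B)\lesssim\lambda^2\nu\big(B\cap\{m(\nabla w)<2t\}\big).
\]
Besicovitch's covering theorem gives $\nu\{m(\nabla w)<t/4\}\le C\lambda^2\nu\{m(\nabla w)<2t\}$. For small $\lambda$ we conclude that
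\[
\mu(\R^n)=\int\frac{d\nu}{m(\nabla w)}\lesssim\nu(\R^n).\qedhere
\]
\end{proof}

\section{The Riesz measure of a Lipschitz supersolution}\label{s5}

In this section $F=F_p$. We prove the following result.

\begin{proposition}\label{conv}
Let $u$ be a supersolution in an open set, with measure $\mu$ and force $b$. Let $E$ be a compact subset with $\mu(E\cap\{b\ne0\})>0$. Then $E$ satisfies \eqref{J}.
\end{proposition}

\subsection{Blow-ups}
A \emph{blow-up} at $x$ is a limit of $(u(x+r_j\,\cdot)-u(x))/r_j$ with $r_j\to0$. If $x$ is a Lebesgue point of $b$ with respect to $\mu$, then by \eqref{divT} every blow-up at $x$ has constant force $b(x)$.

\begin{lemma}\label{N}
Given a Lipschitz bound and vectors $b_0$ and $a\notin\{0,b_0\}$, there is $\delta>0$, locally uniform in $a$, with the following property. Suppose that a supersolution $u$ is within $\delta$ of an affine function of slope $a$ in $B_1$, and that $\int_{B_r}|b-b_0|\,d\mu\le\delta\mu(B_r)$ for all $r\le1$. Then $\mu(B_r)=o(r^n)$ as $r\to0$.
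\end{lemma}

\begin{proof}
Let $X(r)=\inf_\ell r^{-1}\sup_{B_r}|u-\ell|$ over affine $\ell$, and let $a(r)$ be the slope of a minimizer. Fix a small $\delta_1$, and suppose that $X(r)+|a(r)-a|\le\delta_1$. The $p$-harmonic replacement $\bar u$ of $u$ in $B_r$ satisfies $0\le u-\bar u\le2rX(r)$. Since $a\ne0$, it also satisfies $|\nabla\bar u-a(r)|+r|D^2\bar u|\lesssim X(r)$ in $B_{3r/4}$. By \eqref{far},
\[
|a-b_0|\,\mu(B_{r/2})\lesssim(\delta_1+\delta)\mu(B_r),
\]
so $\mu(B_{r/2})\le2^{-n-1}\mu(B_r)$.

The second inequality in \eqref{far} and the Lipschitz bound show that $u-\bar u$ oscillates by at most $Cr\theta_\mu(B_r)^{1/(n+2)}$ in $B_{r/2}$. Hence, for a small fixed $t$,
\[
X(tr)\le\tfrac12X(r)+C\theta_\mu(B_r)^{1/(n+2)} .
\]
By compactness, $\theta_\mu(B_{1/2})\to0$ as $\delta\to0$. So for small $\delta$, induction shows that $\theta_\mu(B_r)\lesssim\theta_\mu(B_{1/2})r^2$ and that $\sum_kX(t^k/2)$ is much smaller than $\delta_1$. The assumption on $X(r)$ and $a(r)$ therefore persists at all scales.
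\end{proof}

At $\mu$-almost every point, $\liminf_{r\to0}r^{-n}\mu(B(x,r))>0$. This has two consequences.
\begin{enumerate}
\item[(N1)] At $\mu$-almost every $x$, each affine blow-up has slope $0$ or $b(x)$.
\item[(N2)] If $v$ has constant force $b_0$ and is close enough in $2B$ to an affine function of slope $a\notin\{0,b_0\}$, then $\mu_v(B)=0$.
\end{enumerate}

\subsection{The case of affine blow-ups}
Suppose that all blow-ups are affine at $\mu$-almost every point of $E$. The set of blow-ups at a point is connected. So by (N1) and Lemma~\ref{force}, $u$ is differentiable with $\nabla u=b$ at $\mu$-almost every point of $E$.

Choose $\xi_0\ne0$ in the essential range of $b|_E$, and let $s>0$ be small. By Egorov's theorem there are a ball $B=B(x_0,r)$ and a compact set $G\subset E\cap B$ with $x_0\in G$ and $\mu(G)>0$, such that
\[
u(y)\ge u(x)+\xi_0\cdot(y-x)-s|y-x|\quad\text{for }x\in G,\ y\in\overline{30B}.
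\]
Define
\begin{align*}
u_1(x)&=\min_{y\in\overline{30B}}\big(u(y)+\xi_0\cdot(x-y)+2s|x-y|\big),\\
u_2(x)&=u(x_0)+\xi_0\cdot(x-x_0)+5sr-3s|x-x_0| .
\end{align*}
For $x\in6B$ the minimum is attained in $24B$. So $u_1$ is locally an infimum of translates of $u$ plus constants, and hence a supersolution in $6B$. The function $u_2$ is concave, $u_2\ge u_1$ in $B$, and $u_2\le u_1$ outside $5B$. Thus $\tilde u=\min(u_1,u_2)$ is a supersolution in $\R^n$ with $|\nabla\tilde u-\xi_0|\le3s$. In $B$ we have $\tilde u\le u$, with equality on $G$. By Lemma~\ref{kato}, $\mu_{\tilde u}\ge\mu|_G$.

By \eqref{subst}, it now suffices to show that the integral in \eqref{J}, restricted to $r<1$ and to a bounded set, is finite for the measure of any entire supersolution $\tilde w$ of an almost linear equation with $|\nabla\tilde w|\le1$.

For $\delta>0$, let $w$ be the solution of $w-\delta\div A(\nabla w)=\tilde w$ with $w-\tilde w$ bounded. Comparison with translates of $w$, with $\tilde w$, and with its mollifications gives $|\nabla w|\le1$ and $0\le\tilde w-w\lesssim\sqrt\delta$. So Section~\ref{s3} applies to $w$ and to the bounded Lipschitz density $\nu=(\tilde w-w)/\delta$, and \eqref{H} holds with $\tau\approx1$. Let
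\[
M=\sup_{x,\ r\le1}r^{1-n}\int_{B(x,r)}|\nabla U-(\nabla U)_{B(x,r)}|^2d\nu ,
\]
which is finite because $\nu$ is bounded.

Normalize a ball $B_0$ of radius at most one. On $\supp\chi$ we have $\nabla U_\chi=\chi(\nabla U-(\nabla U)_{B_0})+O(1)$. Indeed, the commutator of $\chi$ with the Riesz kernel is $O(|x-y|^{2-n})$, and the distant part of $\nu$ contributes a constant plus $O(1)$. Hence $\cE\lesssim1+M$. Since $\nabla U=\nabla w-h$, \eqref{mainB} gives $M\lesssim1+\ve^2M$. Thus $M\lesssim1$ and $\cE\lesssim1$, uniformly in $\delta$.

Let $B$ have radius $r$. As $x\mapsto Z_x(y)-Z_x(\tilde y)$ is affine,
\[
|\nabla U(y)-\nabla U(\tilde y)|^2r^{n+1}\beta_\nu(B)^2\le\int_B|Z_x(y)-Z_x(\tilde y)|^2d\nu(x).
\]
Averaging over $y,\tilde y\in2B$ yields $\beta_\nu(B)^2\theta_\nu(B)\nu(B)\lesssim\int_Bd(x,3r)^2d\nu$. Sum this over lattice balls of all dyadic radii near a given unit ball. By \eqref{mainA} the sum is bounded uniformly in $\delta$. Each term is lower semicontinuous under weak convergence, so the sum is finite for $\mu_{\tilde w}$ as well. It dominates the required integral. This proves Proposition~\ref{conv} in the present case.

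\subsection{Blow-ups with an extremal gradient}
Fix $b_0,c\in\R^n$ and $M>\max(|c|,|c-b_0|)$. Let $\mathcal B$ be the class of entire supersolutions $v$ with constant force $b_0$ and $|\nabla v-c|\le M$. It is closed under translations, dilations and limits. Fix $a$ with $|a-c|=M$, so that $a\notin\{0,b_0\}$. Choose coordinates with $e_n=(b_0-a)/|b_0-a|$.

If $v\in\mathcal B$ is $p$-harmonic in a ball and $\nabla v=a$ at one of its points, then $\nabla v\equiv a$ in that ball. This is the strong maximum principle for $(a-c)\cdot\nabla v$.

\begin{lemma}\label{half}
Let $v\in\mathcal B$ be non-affine, and let $S=\{\nabla v=a\}$ have positive measure. Then, up to a null set, $S=\{y_n>t\}$ for some $t$. Moreover, $\theta_{\mu_v}(B)\gtrsim1$ for balls centered on $\{y_n=t\}$, and $(a-c)\cdot e_n<0$.
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{nondeg}
\tfrac14\le|S\cap B|/|B|\le\tfrac34\quad\Longrightarrow\quad\theta_{\mu_v}(2B)\gtrsim1 .
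\end{equation}
Otherwise, normalized counterexamples $v_j$ converge to a function that is $p$-harmonic in $B_2$ and has gradient $a$ on a set of positive measure. This limit is affine in $B_2$. By (N2), $v_j$ is $p$-harmonic in $B_1$ for large $j$. Then $\nabla v_j\equiv a$ in $B_1$, a contradiction.

Let $q_r(y)=|S\cap B(y,r)|/|B_r|$, and let $\Phi$ be a Lipschitz function equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac34,1]$. By \eqref{nondeg}, $|\nabla\Phi(q_r)(y)|\lesssim r^{-n}\mu_v(B(y,2r))$. Letting $r\to0$, we see that $S$ has locally finite perimeter.

At $\cH^{n-1}$-almost every point of the reduced boundary, with inner normal $m$, the measure $\mu_v$ blows up to a multiple of $\sigma_{m^\perp}$. This multiple is positive by \eqref{nondeg}. A blow-up of $v$ there has gradient $a$ in $\{y\cdot m>0\}$. In the other half-space it is $p$-harmonic with affine boundary values, and hence $C^1$ up to the boundary. A second blow-up is therefore a wedge in $\mathcal B$, with slopes $a$ and $a+sm$ for some $s>0$.

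By \eqref{wedge}, $b_0$ lies strictly between these slopes, so $m=e_n$. Also, $|a+se_n-c|\le M$ gives $(a-c)\cdot e_n<0$. Since the normal of $S$ is constant, $S$ is a half-space. The density bound follows from \eqref{nondeg}.
\end{proof}

Let $\mathcal F$ be the class of $v\in\mathcal B$ with $v(0)=0$ and $S=\{y_n>0\}$. By Lemma~\ref{half}, it is compact.

\subsection{The case of non-affine blow-ups}
Suppose now that non-affine blow-ups exist on a subset of $E$ of positive $\mu$-measure. We show that $E$ meets a Lipschitz graph in positive $\cH^{n-1}$-measure. By Lemma~\ref{lin}, this completes the proof of Proposition~\ref{conv}.

\emph{Step 1: Choice of a point and a scale.} For $c\in\mathbb Q^n$, let $M_c(x)$ be the supremum of $\|\nabla v-c\|_\infty$ over all blow-ups $v$ at $x$. This is a Borel function, since it equals $\sup_q\limsup_{r\to0}(\avg{B(x,r)}|\nabla u-c|^q)^{1/q}$.

Suppose that a blow-up with constant force $b(x)$ has gradient in the segment $[0,b(x)]$. Then it depends on one variable, and $G(s)$ from \eqref{wedge} is constant along its slopes $b(x)+sm$. So it is affine. Hence there is $c$ such that $M_c(x)>\max(|c|,|c-b(x)|)$ on a subset of $E$ of positive measure.

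Fix a typical point $x$ of this subset, and put $b_0=b(x)$ and $M=M_c(x)$. By the differentiation theorem, applied to countably many sets, we may assume the following. For each $\delta>0$ there are $r_\delta>0$ and a set $G_\delta\subset E$ of $\mu$-density one at $x$ such that, for $y\in G_\delta$ and $r<r_\delta$,
\begin{equation}\label{good}
\int_{B(y,r)}|b-b_0|\,d\mu\le\delta\mu(B(y,r)),\qquad\avg{B(y,r)}(|\nabla u-c|-M)_+\le\delta,
\end{equation}
and $\liminf_{r\to0}r^{-n}\mu(B(y,r))>0$.

Choose blow-ups $v_j$ at $x$ and points $y_j$ with $\nabla v_j(y_j)\to a$, where $|a-c|=M$. For large $j$, the function $v_j$ is non-affine by (N1), and $y_j\notin\supp\mu_{v_j}$ by (N2). Normalize the largest ball around $y_j$ that misses this support, and pass to a limit $v\in\mathcal B$. Then $\nabla v(0)=a$, so $\nabla v\equiv a$ in $B_1$. By (N2), $v$ is not affine. So after a translation, $v\in\mathcal F$.

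By a diagonal argument, $v$ is a limit of rescalings of $u$, at scales tending to zero, in which the measure of the complement of each $G_\delta$ tends to zero on bounded sets.

\emph{Step 2: A stopping time.} Put
\[
\zeta=\nabla u-a,\qquad e=\frac{a-c}{(a-c)\cdot e_n},\qquad z=e\cdot\zeta .
\]
Then $e\cdot e_n=1$ and $z\ge-C(|\nabla u-c|-M)_+$. We shall choose $C_0$ large, then $K$ large, then $\kappa$ small, and finally $\eta$ small. Implicit constants do not depend on these parameters, and $o(1)$ refers to $\eta\to0$. Let $G=G_{\eta^3}$.

We attach heights $h_I$ to certain dyadic cubes $I\subset[0,1)^{n-1}$. For $I$ with center $x_I$ and side $\ell$, put $p_I=(x_I,h_I)$ and
\[
W_I=\{|y'-x_I|<4(n+|e|)\ell,\ \ \ell/2<y_n-h_I<\ell\}.
\]
We call $I$ \emph{flat} if $(u(p_I+\ell\,\cdot)-u(p_I))/\ell$ is within $\epsilon$ of a member of $\mathcal F$ in $B_{1/\epsilon}$. We call $I$ \emph{stopped} if one of the following holds:
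\[
\text{(S1)}\ \avg{W_I}z^2>\eta^2,\qquad\text{(S2)}\ \avg{W_I}|\zeta|^2>K^2\eta^2,\qquad\text{(S3)}\ \mu(B(p_I,n\ell)\setminus G)>\eta^3\ell^{n-1}.
\]

We claim that $\epsilon=\epsilon(\eta)=o(1)$ can be chosen so that the children of a flat, non-stopped cube are flat at a common height $h_I+o(1)\ell$. Indeed, fix a small $\epsilon$ and let $\eta\to0$ along a sequence of such cubes. Flatness gives $\mu(B(p_I,\ell))\gtrsim\ell^{n-1}$, so this ball meets $G$. By \eqref{good}, every limit of the normalized functions lies in $\mathcal B$, and its gradient equals $a$ on the limit of the sets $W_I$. By Lemma~\ref{half}, it is a translate of a member of $\mathcal F$, up to a constant. The height of the translation tends to zero with $\epsilon$, by the compactness of $\mathcal F$. This proves the claim.

By Step 1 we can rescale $u$ so that the following hold:
\begin{itemize}
\item \eqref{good} holds with $\delta=\eta^3$ for all $y\in G$ and $r<1/\eta$;
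\item all cubes of side at least $\eta^3$ are flat at height $0$ and are not stopped;
\item $\mu(B_{4n}\setminus G)\le\eta^4$ and $\int_{B_{4n}\cap\{y_n>0\}}|\zeta|\,dy\le\eta^3$.
\end{itemize}
Subdividing all non-stopped cubes, we obtain a tree of flat cubes. Comparing nearby ancestors of equal size, we get
\[
|h_I-h_J|\le\epsilon'\big(\ell(I)+\ell(J)+\dist(I,J)\big),\qquad\epsilon'=o(1),
\]
for all cubes in the tree. Hence $g(y')=\inf_I\big(h_I+\epsilon'(\ell(I)+\dist(y',I))\big)$ is $\epsilon'$-Lipschitz, and $|g-h_I|\lesssim\epsilon'\ell(I)$ on $I$. In particular, $|g|\lesssim\eta^3$ on the unit cube.

If $y'$ lies in no stopped cube, then $(y',g(y'))$ is a limit of points of $G$, and so it belongs to $E$. It remains to show that such $y'$ form a set of positive measure.

\emph{Step 3: Linearization.} Consider tree cubes $I$ of side at most $\eta$ as $\eta\to0$. Rescale so that $p_I=0$ and $\ell=1$. On a smooth domain $D\Subset\{y_n>0\}$, the function $u$ is $o(1)$-close to an affine function of slope $a$. By Lemma~\ref{N}, $D$ does not meet $G$. Since the ancestors of $I$ are not stopped, $\mu(D)\le C_D\eta^3$.

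Let $\bar u$ be the $p$-harmonic replacement of $u$ in $D$. Then $\nabla u-\nabla\bar u=o(\eta)$ in $L^2_{\rm loc}(D)$. The function $\bar z=e\cdot(\nabla\bar u-a)$ solves a uniformly elliptic equation, and $\bar z\ge-o(\eta)$ locally by \eqref{good}. Harnack's inequality and the failure of (S1) for the ancestors $J$ give $\bar z=O(\eta)$ locally. Integrating $\partial_e\nabla\bar u=\nabla\bar z$ in the direction $e$ up to some $W_J$, and using the failure of (S2), we get $\nabla\bar u-a=O(K\eta)$ locally.

Thus, along subsequences, $\zeta/\eta\to\nabla f$ in $L^2_{\rm loc}(\{y_n>0\})$, where $\div(DA(a)\nabla f)=0$. Moreover, $\partial_ef\ge0$, and $\partial_ef(Re_n)\lesssim1$ for $R\ge1$. So $\partial_ef$ is the Poisson integral of a measure $\lambda\ge0$ with $\lambda(B_R)\lesssim R^{n-1}$ for $R\ge1$. Since $|\nabla\partial_ef|\lesssim\partial_ef/y_n$, integration in the direction $e$ gives
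\begin{equation}\label{L1}
\int_{|y'|<n}|\nabla f(y',t)|\,dy'\lesssim K+\log(1/t)\quad\text{for }0<t<\tfrac12 .
\end{equation}
The part of $\lambda$ outside $B_R$ contributes $O(1/R)$ to $\partial_ef$ on $W_I$. So if the cubes satisfy (S1), then $\lambda(B_{C_1})\gtrsim1$ for some constant $C_1$. In that case
\begin{equation}\label{L2}
\int_{|y'|<2C_1}\partial_ef(y',t)\,dy'\gtrsim1\quad\text{for }0<t<1 .
\end{equation}

\emph{Step 4: Two flux identities.} Fix $0<\ell_0<\eta^3$ and let
\[
D(y')=\max\Big(\ell_0,\ \sup_{I\text{ stopped}}\big(\ell(I)-\dist(y',I)/C_0\big)\Big).
\]
This function is $C_0^{-1}$-Lipschitz. The unit cube is partitioned into tree cubes $I$ on which $D\approx\ell(I)$.

Let $\psi(y')$ be a cut-off in the unit cube that equals one on its middle half. For $s\in\{1,\kappa\}$ put $t_s=(y_n-g)/(sD)$, and let $\sigma_s$ be the measure $\psi\,(sD)^{-1}dy$ on $\{\frac18<t_s<8\}$. We use the test function
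\[
\varphi_s=\psi(y')\,\psi_1(y_n)\min\big((t_s-\tfrac18)_+,\,8-\tfrac18\big),
\]
where $\psi_1=1$ for $y_n<\frac12$ and $\psi_1=0$ for $y_n>1$. Then
\[
\nabla\varphi_s\,dy=\big(e_n+O(s/C_0)+o(1)\big)\,d\sigma_s+O(1)\,dy .
\]
The last term, integrated against $|\zeta|$ over $\supp\varphi_s$, is $O(\eta^3)$. By flatness and Lemma~\ref{N}, $\supp\varphi_s$ does not meet $G$, so $\int\varphi_s\,d\mu\lesssim\eta^4$.

First test the $e$-component of $\div T(\nabla u,a)=(b-a)\mu$ with $\varphi_1$. Since $a\ne0$, the scalar part of $T(\nabla u,a)$ is comparable to $|\zeta|^2$, while the other part contributes $O(|z||\zeta|)$. For large $C_0$ we obtain the Rellich inequality
\begin{equation}\label{rell}
\int|\zeta|^2d\sigma_1\lesssim\int z^2d\sigma_1+\eta^3\lesssim\eta^2 ,
\end{equation}
where the last step uses Step 3 on each cube of the partition.

Next, choose an antisymmetric matrix $Q$ such that $(DA(a)+Q)^Te_n$ is a positive multiple $\gamma e$ of $e$. This is possible because $e\cdot e_n=1$. The field $Y=A(\nabla u)-A(a)+Q\zeta$ satisfies $\div Y=-\mu$, $|Y|\lesssim|\zeta|$ and $Y\cdot e_n=\gamma z+O(|\zeta|^2)$. By Step 3, both $\int|\zeta|^2d\sigma_\kappa$ and $\int z_-\,d\sigma_\kappa$ are $o(\eta)$. Testing with $\varphi_\kappa$ and using \eqref{L1}, we get
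\begin{equation}\label{flux}
\int z_+\,d\sigma_\kappa\lesssim(\kappa+o(1))\int|\zeta|\,d\sigma_\kappa+o(\eta)\lesssim\kappa\big(K+\log(1/\kappa)\big)\eta+o(\eta).
\end{equation}

\emph{Step 5: Counting the stopped cubes.} Call a stopped cube $I$ with $\ell(I)>\ell_0$ \emph{dominant} if $D=\ell(I)$ at some point of $\overline I$. Then $\frac12\ell(I)\le D\le2\ell(I)$ within distance $C_0\ell(I)/4$ of $x_I$. Let $y'$ lie in a stopped cube of side greater than $\ell_0$. A cube $I$ attaining the supremum that defines $D(y')$ is dominant, and $y'\in3C_0I$.

Consider those $y'$ that lie in the middle quarter of the unit cube. By Vitali's lemma, they are covered by fixed dilates of disjoint cubes $3C_0I$ with $I$ dominant. Take $C_0$ much larger than $C_1$, $n$ and $|e|$.

A cube of type (S2) contributes at least $cK^2\eta^2\ell(I)^{n-1}$ to the left-hand side of \eqref{rell}. By \eqref{L2} and Harnack's inequality, a cube of type (S1) contributes at least $c\eta\ell(I)^{n-1}$ to the left-hand side of \eqref{flux}. For the cubes of type (S3), $\sum\ell(I)^{n-1}\le\eta$. So the set of these $y'$ has measure at most
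\[
C(C_0)\big(K^{-2}+\kappa(K+\log(1/\kappa))+o(1)\big).
\]
By the choice of $K$, $\kappa$ and $\eta$, this is less than half of the measure of the middle quarter, uniformly in $\ell_0$. Letting $\ell_0\to0$ completes the proof of Proposition~\ref{conv}.\qed

\section{Proofs of Theorems~\ref{thm1} and~\ref{thm2}}

\begin{lemma}\label{sub}
Suppose that $E$ does not satisfy \eqref{J}. Let $k\ge0$, with $k=0$ if $p<2$. If $u$ is locally Lipschitz in an open set $\Omega$ and $-\Delta_pu\le k$ in $\Omega\setminus E$, then $-\Delta_pu\le k$ in $\Omega$.
\end{lemma}

\begin{proof}
Suppose not. Weak and viscosity subsolutions coincide \cite{JLM,JJ}. So some quadratic polynomial $\varphi$ touches $u$ from above at a point $x_0$, with $-\Delta_p\varphi(x_0)>k$ and $\nabla\varphi(x_0)\ne0$. For $p<2$, the last property is part of the definition in \cite{JLM}. For $p>2$ it is automatic, and for $p=2$ we add a linear function to $u$.

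Choose $t>0$ so that $q=\varphi+t|x-x_0|^2$ satisfies $-\Delta_pq(x_0)=k$. Let $\bar u$ solve $-\Delta_p\bar u=k$ in $B=B(x_0,r)$ with boundary values $q$. Quadratic barriers give $\bar u=q+o(r^2)$. Fix $r$ so small that $\nabla\bar u$ is close to $\nabla\varphi(x_0)$ in $\frac34B$, and that $m=\max_{\overline B}(u-\bar u)$ is attained only in $\frac12B$.

For small $s>0$, let $v$ solve the obstacle problem for $-\Delta_pv=k$ in $B$, with obstacle $u$ and boundary values $\bar u+m-s$. Then
\[
\bar u+m-s\le v\le\bar u+m .
\]
The measure $\mu_0=-\Delta_pv-k\,dx\ge0$ is nonzero, because $v\ge u>\bar u+m-s$ somewhere. It is supported in the contact set, which lies in $\frac12B$. As in \cite{KZ}, it is also supported in $E$: in a ball disjoint from $E$, the solution with boundary values $v$ lies between $u$ and $v$, and so equals $v$ by minimality.

Near $\partial(\frac34B)$ the function $v$ solves the equation, so it is Lipschitz there, uniformly in $s$. Comparison with $v(\cdot+y)+C|y|$ shows that the same holds in $\frac34B$. By \eqref{far}, the force $b$ of $v$ satisfies
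\[
\Big|\int(b-\nabla\bar u)\,d\mu_0\Big|\le Cs\,\mu_0(B),
\]
with $C$ independent of $s$. For small $s$, it follows that $b\ne0$ on a set of positive $\mu_0$-measure. By Proposition~\ref{conv}, $E\cap\overline{\frac12B}$ satisfies \eqref{J}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
If \eqref{J} holds, then $E$ is not $p$-removable by Proposition~\ref{constr}. If \eqref{J} fails, apply Lemma~\ref{sub} with $k=0$ to $u$ and to $-u$. The last assertion follows from Lemma~\ref{lin}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
If \eqref{J} holds, the function from Proposition~\ref{constr} is a time-independent counterexample.

Suppose that \eqref{J} fails. Then $|E|=0$, since otherwise Lebesgue measure on $E$ would satisfy \eqref{J}. Working in compactly contained cylinders, define
\[
u^\delta(x,t)=\sup_s\big(u(x,s)-|t-s|^2/\delta\big).
\]
This function is Lipschitz in $(x,t)$. Outside $E\times(0,T)$ it is a supremum of solutions, and hence a weak subsolution; see \cite{KKP}. So for almost every $t$,
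\begin{equation}\label{slice}
-\Delta_pu^\delta(\cdot,t)\le-\partial_tu^\delta(\cdot,t)\quad\text{outside }E,
\end{equation}
and the right-hand side is bounded by a constant $k$. By Lemma~\ref{sub}, $\Delta_pu^\delta(\cdot,t)+k\,dx$ is a nonnegative measure across $E$. As $|E|=0$, inequality \eqref{slice} also holds across $E$.

Thus $u^\delta$ is a weak subsolution in the whole cylinder. So is its locally uniform limit $u$, by \cite[Theorem 5.3]{KKP}. The same argument applies to $-u$.
\end{proof}

\end{document}
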